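\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Dm}{\Delta_{\min}}

\title{A Dr\'ezet--Le Potier theorem for $\mathbb{P}^{3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which slopes and discriminants occur for slope semistable sheaves $E$ on $\PP^3$ with $\chi(E,E)<0$. As on the plane, the answer is the region above a fractal curve built from exceptional bundles, but each arc of the curve now comes from a pair of bundles. We also prove a second inequality, attained by syzygy bundles, which gives the asymptotics of the sharp Bogomolov inequality near integer slopes.
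\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Theorem}
For a sheaf $E$ of rank $r>0$ on a complex projective space, the slope and the discriminant are
$$\mu(E)=\frac{\ch_1(E)}{r},\qquad \Delta(E)=\frac{\mu(E)^2}{2}-\frac{\ch_2(E)}{r}.$$
Bogomolov's inequality says that $\Delta\geq 0$ for slope semistable sheaves. The \emph{sharp Bogomolov inequality} asks for the pairs $(\mu,\Delta)$ that actually occur. On $\PP^2$, Dr\'ezet and Le Potier answered this question in terms of exceptional bundles \cite{DLP85}, and their answer is one of the main reasons to study exceptional bundles in higher dimension.

Much less is known on $\PP^3$. Li \cite{Li19a} and Koseki \cite{Kos20} improved Bogomolov's inequality. Schmidt \cite{Sch21} found the sharp bounds in rank at most $4$, and asked whether the optimal bound over all ranks is a continuous function of the slope. Gould \cite{Gou22} classified the exceptional bundles obtained from line bundles by mutations. He also observed that the vanishing of $\Ext^2$ on which the argument of \cite{DLP85} rests is false on $\PP^3$. Liu \cite{Liu23} showed that certain numerically possible exceptional bundles do not exist.

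On $\PP^3$ we have $\chi(E,E)=r^2(1-4\Delta(E))$. In this paper we determine the sharp Bogomolov inequality in the whole range $\chi(E,E)<0$, that is, for $\Delta>1/4$.

Let $(E_i)_{i\in\mathbb Z}$ be a \emph{constructive helix}: a helix obtained from $(\OO(i))_{i\in\mathbb Z}$ by mutations and a shift of the indices. Let $q_i$ be the quadratic polynomial with leading coefficient $1/2$ such that $q_i(\mu(E_j))=\Delta(E_j)$ for $j=i,i+1$. Define
\begin{equation}\label{delta}
\delta(\mu)=\sup_{(E_i)}\ \min_{i\text{ even}}\ q_i(\mu),
\end{equation}
where the supremum is over all constructive helices.

\begin{theorem}[Theorem \ref{main}]\label{mainintro}
Every slope semistable sheaf $E$ on $\PP^3$ satisfies $\Delta(E)\geq\delta(\mu(E))$. For rational numbers $\mu$ and $\Delta>1/4$, a slope semistable sheaf of slope $\mu$ and discriminant $\Delta$ exists if and only if
$$\Delta\geq \delta(\mu).$$
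When this inequality is strict, $\ch_3/r$ can in addition be any rational number.
\end{theorem}

The rank is not prescribed here, so the theorem concerns Chern characters up to scaling. The set where $\delta>1/4$ consists of infinitely many intervals in each period, and on each of them $\delta$ is computed by a single helix. For example,
$$\delta(\mu)=\tfrac12\min\{\mu(\mu+1),\ (1-\mu)(2-\mu)\}\qquad\text{for}\quad \tfrac{\sqrt3-1}{2}<\mu<\tfrac{3-\sqrt3}{2}.$$
This interval contains $11/27$. Exceptional bundles are stable and have $\Delta<1/4$, so we recover Liu's theorem that none has rank $27$ and degree $11$.

Let $\Dm(\mu)$ be the infimum of the discriminants of slope semistable sheaves of slope $\mu$. Along the way we show that $\Dm$ is H\"older continuous (Proposition \ref{holder}), which answers the continuity part of \cite[Question 1.2]{Sch21}. We do not determine $\Dm$ completely where it is less than $1/4$. In that range there is an obstruction of a different kind.

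\begin{theorem}[Theorem \ref{conic}, Corollary \ref{cusp}]\label{conicintro}
Let $E$ be a slope semistable sheaf on $\PP^3$ of slope $\mu\in[-1,1]$, and let $u=|\mu|(3-|\mu|)/2$. Then $\Delta(E)\geq \sqrt u-u$, and equality holds for infinitely many slopes. Moreover $\Dm(\mu)\sim\sqrt{3|\mu|/2}$ as $\mu\to0$.
\end{theorem}

Since $\delta(\mu)\leq 2|\mu|$, the hypothesis $\Delta>1/4$ cannot be dropped from Theorem \ref{mainintro}.

\subsection{Outline of the paper}
The lower bound is proved in Section \ref{polygons}. We test a stable sheaf $E$ against a \emph{torsion} sheaf $T$ resolved by an exceptional pair. Then $\chi(E,T)$ does not involve $\ch_3(E)$, and duality exchanges the roles of $\Hom(E,T)$ and $\Ext^2(E,T)$. Hence both groups vanish for a minimal counterexample. The input for this argument is the bound given by the previous helix, so the proof is an induction on mutations. The same section constructs stable sheaves on the curve $\Delta=\delta(\mu)$ from Kronecker modules.

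In Section \ref{modifications} we modify sheaves along planes and quartic surfaces to show that $\Dm\leq1/4$ on an explicit interval around each exceptional slope. In Section \ref{results} a descent shows that the two constructions account for all slopes. Theorem \ref{conicintro} is proved in Section \ref{further}.

\section{Preliminaries}

This section fixes conventions and recalls what we need about helices and Kronecker modules. A general reference for semistable sheaves is \cite{HL10}.

From now on, \emph{(semi)stable} means torsion free and slope (semi)stable. A torsion free sheaf has a filtration whose quotients are stable of non-increasing slopes. We call these quotients its \emph{factors}. Passing to the double dual preserves stability, rank and slope, and does not decrease $\ch_2$. If $E$ is reflexive, then $\ch_2(E^\vee)=\ch_2(E)$.

As in \cite{Li19a}, we represent a sheaf of positive rank by the point $(\mu,\ch_2/r)\in\mathbb R^2$. To a line $\ell(x)=sx+t$ we attach the additive function
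$$\theta_\ell=\ch_2-s\,\ch_1-t\,r .$$
Thus $\theta_\ell(E)/r(E)$ is the height of $E$ above $\ell$. Twisting by a line bundle acts on $\mathbb R^2$ by an affine map that preserves heights. Riemann--Roch gives
\begin{equation}\label{RR}
\chi(E,F)+\chi(F,E)=r(E)r(F)\left(2(\mu(E)-\mu(F))^2+2-4\Delta(E)-4\Delta(F)\right).
\end{equation}
In particular, an exceptional bundle of rank $r$ has $\Delta=\frac14(1-r^{-2})$.

All helices below are constructive. A \emph{pair} means two consecutive members of such a helix, and a \emph{constructive slope} is the slope of a member. The duals of the members of a helix, in reverse order, form a helix.

\begin{lemma}[\cite{GR87,Bon89,Zub90}]\label{helix}
Let $(E_i)$ be a helix.
\begin{enumerate}
\item The $E_i$ are stable vector bundles of strictly increasing slopes, and $E_{i+4}=E_i(4)$. Any four consecutive members form a full strong exceptional collection.
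\item A pair $(A_0,A_1)=(E_i,E_{i+1})$ extends by mutations to a sequence of bundles $(A_k)_{k\in\mathbb Z}$ with exact sequences
$$0\longrightarrow A_{k-1}\longrightarrow A_k^{h}\longrightarrow A_{k+1}\longrightarrow 0,$$
where $h=\hom(A_k,A_{k+1})$ is independent of $k$. Replacing $(E_i,E_{i+1})$ and its twists by $(A_k,A_{k+1})$ and its twists gives a helix.
\item For each point $x\in\PP^3$ there is an exact sequence, with all $n_i>0$,
$$0\longrightarrow E_0^{n_0}\longrightarrow E_1^{n_1}\longrightarrow E_2^{n_2}\longrightarrow E_3^{n_3}\longrightarrow\OO_x\longrightarrow0 .$$
\end{enumerate}
\end{lemma}

Part (3) is the generalized Beilinson resolution of $\OO_x$, and the $n_i$ are the ranks of the bundles in the dual collection. We call $(A_k)$ the \emph{series} of the pair.

\begin{lemma}\label{series}
Let $(A_k)$ be a series. Put $r_k=r(A_k)$ and $u_k=\mu(A_{k+1})-\mu(A_k)$.
\begin{enumerate}
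\item The $A_k$ lie on one line, $h\geq3$, and
$$r_{k+1}u_k=r_{k-1}u_{k-1},\qquad u_{k-1}u_k<\frac1{2r_k^2}.$$
\item As $k\to\pm\infty$, the slopes $\mu(A_k)$ tend to irrational numbers $\xi^{\pm}$. These are the slopes at which the line meets the parabola $\Delta=1/4$.
\item Every rational number $\mu>\xi^+$ is the slope of a class $n[A_1]-m[A_0]$ of positive rank with $m,n>0$ and $m^2+n^2<hmn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Collinearity and the first formula follow from $[A_{k-1}]+[A_{k+1}]=h[A_k]$. By (\ref{RR}),
$$h=2r_{k-1}r_ku_{k-1}^2+\frac{r_k}{r_{k-1}}+\frac{r_{k-1}}{r_k}.$$
Hence $h\geq3$ and $r_{k+1}=hr_k-r_{k-1}>2r_{k-1}r_k^2u_{k-1}^2$, which proves (1). It also follows that $\lambda^{-1}<r_1/r_0<\lambda$, where $\lambda>1$ is the irrational number with $\lambda+\lambda^{-1}=h$.

The slope of $[A_1]-t[A_0]$ increases from $\mu(A_1)$ to $\infty$ as $t$ goes from $0$ to $r_1/r_0$. The Euler pairing of this class with itself is $1-ht+t^2$. The bundles $A_k$ with $k\geq 1$ correspond to values of $t$ increasing to $\lambda^{-1}$. This proves (3) and the claim about $\xi^+$. The claim about $\xi^-$ is dual.
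\end{proof}

A \emph{Kronecker module} over a pair $(A_0,A_1)$ is a map $M\otimes A_0\to N\otimes A_1$, where $M$ and $N$ are vector spaces. Equivalently, it is a representation of the quiver with two vertices and $h$ parallel arrows. The $\RHom$ of two representations equals the $\RHom$ of the corresponding two-term complexes on $\PP^3$. A module of dimension $(m,n)$ is \emph{semistable} (resp.\ \emph{stable}) if every proper nonzero quotient, of dimension $(m'',n'')$, has $m''/n''\geq m/n$ (resp.\ $>$).

\begin{lemma}[\cite{Dre87,Kin94,SVdB01}]\label{kronecker}
Let $m,n>0$.
\begin{enumerate}
\item If $m^2+n^2<hmn$, then the general module of dimension $(m,n)$ is stable.
\item A module $V$ of dimension $(m,n)$ is semistable if and only if $\RHom(U,V)=0$ for some module $U\neq0$. The same holds with $\RHom(V,U)$ in place of $\RHom(U,V)$.
\end{enumerate}
\end{lemma}

\section{Polygons of helices}\label{polygons}

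In this section we attach a convex polygon to each helix and show that no semistable sheaf lies above it (Proposition \ref{allgood}). Given a helix $(E_i)$, write $\mu_i=\mu(E_i)$. Let $\ell_i$ be the line through $E_i$ and $E_{i+1}$, and put $\theta_i=\theta_{\ell_i}$. Then $q_i(\mu)=\mu^2/2-\ell_i(\mu)$.

\begin{lemma}\label{convex}
Let $\tau=r(E_0)[E_1]-r(E_1)[E_0]$. Then $\chi(-,\tau)$ is a positive multiple of $\theta_2$. The gradients of the lines $\ell_i$ increase strictly with $i$.
\end{lemma}

\begin{proof}
Since $\tau$ has rank $0$, the function $\chi(-,\tau)$ is a linear combination of $r$, $\ch_1$ and $\ch_2$. The coefficient of $\ch_2$ is $\ch_1(\tau)>0$, and the function vanishes on $E_2$ and $E_3$. This proves the first claim. As $\chi(E_1,\tau)=r(E_0)>0$, the bundle $E_1$ lies strictly above $\ell_2$. So $\ell_1$ has smaller gradient than $\ell_2$, and we may shift the indices.
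\end{proof}

\begin{definition}
The \emph{polygon} of the helix is the convex function $\Pi=\max_{i\text{ even}}\ell_i$. Let $v$ be the slope at which $\ell_0$ meets $\ell_2$. The \emph{gap} of the helix is the open interval $(\xi^+,\xi^-)$, where $\xi^+$ is taken for the series of $(E_0,E_1)$ and $\xi^-$ for the series of $(E_2,E_3)$.
\end{definition}

Mutating $(E_0,E_1)$ or $(E_2,E_3)$ does not change the lines of even index. By Lemma \ref{convex}, each such line $\ell_i$ therefore contributes an edge of $\Pi$, and the whole series of $(E_i,E_{i+1})$ lies in the interior of that edge. Since $v$ is rational, it lies in the gap. Definition (\ref{delta}) now reads $\delta(\mu)=\sup(\mu^2/2-\Pi(\mu))$.

The induction is carried by the following requirement on a pair $(A_0,A_1)$.

\begin{condition}\label{cond}
\begin{enumerate}
\item[(a)] Every stable sheaf with slope in $[\mu(A_0),\mu(A_1)]$ lies on or below the line through $A_0$ and $A_1$. It lies strictly below if its slope is in the open interval.
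\item[(b)] There is an injective map $A_0^m\to A_1^n$ with $m\,r(A_0)=n\,r(A_1)>0$.
\end{enumerate}
\end{condition}

Both parts are preserved by twisting and by passing to $(A_1^\vee,A_0^\vee)$.

\subsection{The inequality}

\begin{proposition}\label{below}
If $(E_0,E_1)$ satisfies Condition \ref{cond}, then every semistable sheaf lies on or below $\Pi$.
\end{proposition}

\begin{proof}
It suffices to treat stable sheaves. Suppose some stable sheaf lies strictly above $\Pi$. By (a), its twist by a suitable power of $\OO(4)$ has slope in $(\mu_1,\mu_4)$. On this interval $\Pi=\max(\ell_0,\ell_2,\ell_4)$. Among the stable sheaves strictly above $\Pi$ with slope in $(\mu_1,\mu_4)$, consider those of minimal rank. By Bogomolov's inequality we can choose one of them, $E$, with $\theta_2(E)$ maximal. We may assume that $E$ is reflexive.

Let $T$ be the cokernel of the map $E_0^m\to E_1^n$ in (b). It is pure of dimension $2$. Since $\theta_2(E)>0$, Lemma \ref{convex} gives $\chi(E,T)>0$. So $\Hom(E,T)\neq0$ or $\Ext^2(E,T)\neq0$.

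\medskip\noindent\textbf{Case 1}: $\Hom(E,T)\neq 0$.

Let $K$ be the kernel of a nonzero map $E\to T$. Since $E$ is stable and $T$ is pure, all factors of $K$ have slope less than $\mu(E)$. Let $K'\subset K$ be the Harder--Narasimhan piece formed by the factors of slope greater than $\mu_1$. Put $I=E/K'$ and $W=I\times_TE_1^n$. There are exact sequences
$$0\longrightarrow E_0^m\longrightarrow W\longrightarrow I\longrightarrow0,\qquad 0\longrightarrow K/K'\longrightarrow W\longrightarrow E_1^n .$$
By the second, $W$ is torsion free and its factors have slope at most $\mu_1$. By the first, they have slope at least $\mu_0$, because $I$ is a quotient of $E$. Hence (a) gives $\theta_0(I)=\theta_0(W)\leq0$, and so $\theta_0(K')\geq\theta_0(E)>0$. Since $r(K')\leq r(E)$, some factor $E'$ of $K'$ satisfies
$$\frac{\theta_0(E')}{r(E')}\geq\frac{\theta_0(E)}{r(E)},\qquad \mu_1<\mu(E')<\mu(E),\qquad r(E')\leq r(E).$$
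The lines $\ell_2$ and $\ell_4$ have larger gradient than $\ell_0$. So $E'$ is strictly higher than $E$ above each of them. Thus $E'$ lies strictly above $\Pi$. Minimality forces $r(E')=r(E)$, and then $\theta_2(E')>\theta_2(E)$, a contradiction.

\medskip\noindent\textbf{Case 2}: $\Ext^2(E,T)\neq0$.

Let $T'=\mathcal{E}xt^1(T(4),\OO)$, the cokernel of the dual map $(E_5^\vee)^n\to(E_4^\vee)^m$. By Serre duality,
$$\mathrm H^0(T'\otimes E)=\Ext^1(T(4),E)\neq0 .$$
The sheaf $T'\otimes E$ is the quotient of a torsion free sheaf by a reflexive subsheaf. So it has no nonzero subsheaf of dimension at most $1$. As $E$ is locally free outside finitely many points, a nonzero section of $T'\otimes E$ gives a nonzero map $E^\vee\to T'$. The sheaf $E^\vee$ has the same extremal properties for the helix $(E_{5-i}^\vee)_{i\in\mathbb Z}$ as $E$ has for $(E_i)$. We are back in Case 1.
\end{proof}

\subsection{Sheaves on the polygon}
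On $\PP^2$, the sheaves on the Dr\'ezet--Le Potier curve are described by Kronecker modules \cite{Dre87}. The next lemma gives a similar construction on $\PP^3$. For the pair $(\OO(-1),\OO)$ it produces Steiner sheaves, whose stability is studied in \cite{CHS22}.

\begin{lemma}\label{cokernel}
Suppose $(E_0,E_1)$ satisfies Condition \ref{cond}. Let $f\colon M\otimes E_0\to N\otimes E_1$ be an injective map whose cokernel $C$ has positive rank and slope at most $v$. If $f$ is a (semi)stable module, then $C$ is (semi)stable.
\end{lemma}

\begin{proof}
Let $Q$ be the last factor of $C/\mathrm{torsion}$. Then $\mu_1\leq\mu(Q)\leq\mu(C)\leq v$, so $\theta_0(Q)\leq0$ by Proposition \ref{below}. Let $K=\ker(C\to Q)$ and $W=\ker(N\otimes E_1\to Q)$. Then $W$ is an extension of $K$ by $M\otimes E_0$, and the torsion free quotients of $K$ have slope at least $\mu_1$. Hence the factors of $W$ have slopes in $[\mu_0,\mu_1]$. Since $\theta_0(W)=-\theta_0(Q)\geq0$, part (a) shows that each of these slopes is $\mu_0$ or $\mu_1$.

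Let $W_1\subset W$ be the Harder--Narasimhan piece of slope $\mu_1$, possibly zero. It is saturated in $N\otimes E_1$, so $W_1=N'\otimes E_1$ for a subspace $N'$. For the same reason, the kernel of $M\otimes E_0\to W/W_1$ is $M'\otimes E_0$ for a subspace $M'$. Thus $(M',N')$ is a submodule. The cokernel of $M\otimes E_0\to W/W_1$ satisfies $\ch_1=\mu_0r$ and is a quotient of $K$. So it has $r=\ch_1=0$.

It follows that $Q$ has the same rank and degree as $n''[E_1]-m''[E_0]$, where $(m'',n'')$ is the dimension of the quotient module $(M/M',N/N')$. Semistability of $f$ now gives $\mu(Q)\geq\mu(C)$. Hence $C/\mathrm{torsion}$ is semistable and the torsion of $C$ has codimension at least $2$. This torsion vanishes because $C$ has homological dimension at most $1$. If $f$ is stable, then $\mu(Q)=\mu(C)$ forces $(M',N')=0$, and so $Q=C$.
\end{proof}

\begin{lemma}\label{transfer}
If $(E_0,E_1)$ satisfies Condition \ref{cond}, then $(E_2,E_3)$ satisfies part (b).
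\end{lemma}

\begin{proof}
Let $T$ be as in the proof of Proposition \ref{below}, and choose $x$ outside its support. In the resolution of Lemma \ref{helix}(3), put
$$G=\mathrm{coker}(E_0^{n_0}\to E_1^{n_1})=\ker(E_2^{n_2}\to E_3^{n_3}).$$
This is a nonzero torsion free sheaf lying on both $\ell_0$ and $\ell_2$, so $\mu(G)=v$. The functor $\RHom(-,T)$ kills $E_2$, $E_3$ and $\OO_x$, hence also $G$. By Lemmas \ref{kronecker}(2) and \ref{cokernel}, $G$ is semistable.

We claim that the module $V=[E_2^{n_2}\to E_3^{n_3}]$ is semistable. Let $V''=V/V'$ be a nonzero quotient of dimension $(m'',n'')$. The snake lemma gives
$$G\longrightarrow\ker V''\longrightarrow\mathrm{coker}\,V'\longrightarrow\OO_x\longrightarrow\mathrm{coker}\,V''\longrightarrow0 .$$
So $\ker V''$ has the rank and degree of $m''[E_2]-n''[E_3]$, and in particular it is nonzero. The torsion free quotients of $G$ and of $\mathrm{coker}\,V'$ have slope at least $v$. Hence $\mu(\ker V'')\geq v=\mu(G)$, which says that $m''/n''\geq n_2/n_3$. This proves the claim.

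By Lemma \ref{kronecker}(2) there is a module $U\neq0$ over $(E_2,E_3)$ with $\RHom(U,V)=0$. Also $\RHom(U,G)=0$, so $\RHom(U,\OO_x)=0$. Thus the map $U$ is an isomorphism at $x$, which proves (b).
\end{proof}

\subsection{Induction on mutations}

\begin{proposition}\label{allgood}
For every helix, all semistable sheaves lie on or below $\Pi$. For every rational $\mu$ in the gap, there is a stable sheaf of slope $\mu$ on $\Pi$.
\end{proposition}

\begin{proof}
Call a helix \emph{good} if, for each $i$, the series of $(E_i,E_{i+1})$ contains a pair satisfying Condition \ref{cond}. The helix of line bundles is good by Bogomolov's inequality. We show that mutations of a good helix $(E_i)$ are good.

We may move a pair within its series without changing $\Pi$ or the complementary pair. So by Proposition \ref{below}, all semistable sheaves lie on or below $\Pi$. By Lemma \ref{transfer}, every pair $(E_i,E_{i+1})$ satisfies (b). The right mutation at $(E_0,E_1)$ is a helix
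$$\dots,\ E_{-1},\ E_1,\ R,\ E_2,\ E_3,\ \dots$$
The pairs $(E_1,R)$ and $(E_2,E_3)$ belong to series of the old helix. Each of the pairs $(E_{-1},E_1)$ and $(R,E_2)$ consists of interior points of two different edges of $\Pi$. So both satisfy (a), by convexity. Composing the maps given by (b) for $(E_{-1},E_0)$ and $(E_0,E_1)$, after taking suitable multiples, proves (b) for $(E_{-1},E_1)$. Lemma \ref{transfer}, applied to the new helix, then proves (b) for $(R,E_2)$.

For the left mutation $\dots,E_{-1},L,E_0,E_2,E_3,\dots$ the same argument applies, first to $(E_0,E_2)$ and then to $(E_3,L(4))$. So every helix is good, and the first claim follows.

Now let $\mu\in(\xi^+,v]$ be rational. We may assume that $(E_0,E_1)$ satisfies Condition \ref{cond}. Take $(m,n)$ as in Lemma \ref{series}(3) and sufficiently divisible. A general map $E_0^m\to E_1^n$ is injective by (b), and stable by Lemma \ref{kronecker}(1). Its cokernel lies on $\ell_0$ and is stable by Lemma \ref{cokernel}. The double dual of this cokernel cannot lie above $\Pi$, so it is a reflexive example. Applying this to the dual helix and dualizing gives the slopes in $[v,\xi^-)$.
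\end{proof}

\section{Modifications along surfaces}\label{modifications}

In this section we prove upper bounds for $\Dm$. Helices play no role here.

\subsection{Planes}
Let $H\subset\PP^3$ be a plane and let $3\leq r\leq\binom{k+2}{2}$. Choose $r$ independent sections generating $\OO_H(k)$, and define a vector bundle $R_{r,k}$ by
$$0\longrightarrow R_{r,k}\longrightarrow\OO^r\longrightarrow\OO_H(k)\longrightarrow0 .$$
A reflexive subsheaf of $\OO^r$ of degree $0$ is trivial, and $R_{r,k}$ has no sections. So every nonzero subsheaf of $R_{r,k}$ has degree at most $-1$, and $R_{r,k}$ is stable. We have
$$\ch(R_{r,k})=\left(r,\ -1,\ \tfrac12-k,\ -\tfrac{k^2}2+\tfrac k2-\tfrac16\right),\qquad \Delta(R_{r,k})<\frac kr .$$
Write $R_r$ for the case $k=\lceil\sqrt{2r}\rceil-1$, so that $\Delta(R_r)<\sqrt{2/r}$. Recall that tensoring with a semistable bundle preserves semistability \cite[Theorem 3.1.4]{HL10}, and that $\mu$ and $\Delta$ are additive under tensor products.

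\begin{proposition}\label{holder}
If $\mu,\mu'\in\mathbb Q$ and $|\mu-\mu'|\leq1/3$, then
$$|\Dm(\mu)-\Dm(\mu')|\leq5\sqrt{|\mu-\mu'|}.$$
Hence $\Dm$ extends to a continuous function on $\mathbb R$.
\end{proposition}

\begin{proof}
Write $x=|\mu-\mu'|$ as a finite sum $\sum_{i\geq0}1/r_i$ by the greedy algorithm. Each step at least halves the remainder, so $1/r_i\leq2^{-i}x$. The bundle $\bigotimes R_{r_i}$ and its dual are semistable of slopes $\mp x$. Their discriminant is at most $\sum\sqrt{2^{1-i}x}<5\sqrt x$. Tensoring with these two bundles proves the inequality.
\end{proof}

\begin{lemma}\label{fill}
Let $\mu,\Delta,\gamma\in\mathbb Q$ with $\Delta>\Dm(\mu)$. There is a semistable sheaf with slope $\mu$, discriminant $\Delta$ and $\ch_3/r=\gamma$.
\end{lemma}

\begin{proof}
Choose a semistable sheaf $G_1$ of slope $\mu$ with $\Delta(G_1)<\Delta$. Choose $G_2\subset G_1$ with one-dimensional quotient and $\Delta(G_2)>\Delta$. The bundle $Z=R_{r,k}^\vee\otimes R_r$ with $k=\lceil r^{3/4}\rceil$ has slope $0$. As $r\to\infty$, we have $\Delta(Z)\to0$ and $\ch_3(Z)/r(Z)\to\infty$. So for large $r$, some sum $(G_1^a\oplus G_2^b)\otimes Z$ has discriminant exactly $\Delta$ and $\ch_3/r>\gamma$. A suitable subsheaf of finite colength in a multiple of this sum has the required invariants.
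\end{proof}

\subsection{Quartic surfaces}
The next proposition says that one sheaf with $\Delta<1/4$ forces $\Dm\leq1/4$ on a definite interval. The exact length of this interval is essential in Section \ref{results}. The proof bounds the factors of modifications along a divisor, a method familiar from restriction theorems \cite{Lan04,Li19b}.

\begin{proposition}\label{interval}
Let $E$ be a semistable sheaf with $\Delta(E)<1/4$. Then $\Dm(\beta)\leq1/4$ whenever $w=|\beta-\mu(E)|$ satisfies
$$w\leq2\qquad\text{and}\qquad w(4-w)\leq\tfrac12-2\Delta(E).$$
\end{proposition}

\begin{proof}
We may assume that $E$ is stable. Suppose the claim fails. By continuity it fails for some \emph{transcendental} $\beta$ with $w(4-w)<\frac12-2\Delta(E)$. We will rotate a line about the point $(\beta,\frac{\beta^2}2-\frac14)$ until it touches the stable sheaves, and then find two rational points on it.

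\medskip\noindent\textbf{Step 1}: The supporting line.

Define additive functions $d=\ch_1-\beta r$ and $e=2\ch_2-2\beta\,\ch_1+(\beta^2+\frac12)r$. For a sheaf of positive rank put
$$x=d/r=\mu-\beta,\qquad z=e/r=x^2+\tfrac12-2\Delta .$$
Stable sheaves have $z\leq x^2+\frac12$. Since $\Dm(\beta)>1/4$, there is $\varepsilon>0$ such that stable sheaves with $|x|\leq\varepsilon$ have $z<0$. Hence
$$D=\sup\{\,z(G)/|x(G)|\ :\ G\text{ stable},\ |x(G)|\leq2\,\}$$
is finite. Taking $G=E$ shows that $D>4$. Dualizing if necessary, we assume that the supremum is approached by sheaves with $x>0$. Put $t=2+D/2$, so that $4<t<D$.

For $D'\in[t,D]$, let $\theta=e-D'd$. We claim that a stable sheaf $G$ satisfies
\begin{equation}\label{far}
\theta(G)<0\quad\text{if }\ \tfrac14\leq x<4,\qquad\qquad\theta(G)<2r(G)\quad\text{if }\ 4<x\leq\tfrac{17}4 .
\end{equation}
For $x\leq3$ and for $x>4$, this follows from $z\leq x^2+\frac12$ and $D'>4$. For $3\leq x<4$, the definition of $D$ applied to $G(-4)$ gives $z-8x+16\leq D(4-x)$. Therefore
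$$z\leq Dx-(2D-8)(x-2)\leq Dx-(2D-8)<tx\leq D'x .$$

Call a stable reflexive sheaf $P$ \emph{extremal} for $D'$ if $0<x(P)<4$, $\theta(P)\geq0$, and every stable $G$ with $0<x(G)<4$ satisfies
$$\theta(G)\leq0\ \text{ if }r(G)<r(P),\qquad\theta(G)\leq\theta(P)\ \text{ if }r(G)=r(P).$$
By (\ref{far}), such a sheaf has $\varepsilon<x(P)<1/4$. It also has $\frac12-2\Delta(P)\geq x(D'-x)>0$.

\medskip\noindent\textbf{Step 2}: Maps to a sheaf on a quartic.

Fix a smooth quartic surface $S$ of Picard rank $1$. We normalize slopes on $S$ so that $\OO_S(1)$ has slope $1$. A torsion free sheaf on $S$ of rank $\rho$ and slope $\beta+s$, viewed on $\PP^3$, has
\begin{equation}\label{push}
d=4\rho,\qquad\theta=4\rho\,(2s-4-D').
\end{equation}
Choose $s\in(t-1,t)$ with $\beta+s\in\mathbb Q$. By \cite[Theorem 8.1]{Yos01}, there is a semistable sheaf $F$ on $S$ of slope $\beta+s$ with isotropic Mukai vector. Let $\rho$ be its rank. From now on we assume $D'>2s-4$, which is possible since $2s-4<D$. By (\ref{push}), every nonzero subsheaf of $F$ has $\theta<0$.

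Let $P$ be extremal, of rank $r$, and put $x=x(P)$. We claim that
\begin{equation}\label{manymaps}
\hom(P,F)\geq\chi(P,F)=2r\rho\left((s-x)^2+\tfrac12-2\Delta(P)\right)>0 .
\end{equation}
The equality is Riemann--Roch on $S$. By Serre duality on $S$, it suffices to show that there is no nonzero map from $F$ to the torsion free sheaf $P|_S$.

Suppose such a map has image $F_1$ of rank $\rho_1>0$. Then $F_1$ has slope at least $\beta+s$. Let $P'\subset P(4)$ be the preimage of $F_1(4)$, so that $P'/P=F_1(4)$. Since $2s>D+2$, formula (\ref{push}) gives
$$\theta(P')\geq\theta(P)+4\rho_1(2s+4-D')>\theta(P)+24\rho_1 .$$
On the other hand, the factors $G_j$ of $P'$ have $x\leq x(G_j)\leq x+4$, and
$$\sum_j r(G_j)\,(x(G_j)-x)=4\rho_1.$$
So the factors with $x(G_j)>4$ have total rank less than $2\rho_1$. By (\ref{far}) they contribute at most $4\rho_1$ to $\theta(P')$. By extremality, the others contribute at most $\theta(P)$. This contradiction proves (\ref{manymaps}).

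\medskip\noindent\textbf{Step 3}: Kernels.

Let $V$ be the kernel of any map $P^m\to F$. Let $V_+\subset V$ be the Harder--Narasimhan piece formed by the factors with $x>0$, and put $I=P^m/V_+$. There is an exact sequence $0\to V/V_+\to I\to F$. So the torsion of $I$ embeds in $F$ and has $\theta\leq 0$. Let $\bar I=I/\mathrm{torsion}$. It is a quotient of $P^m$, and multiplication by the equation of $S$ embeds $\bar I(-4)$ in $V/V_+$. Hence all factors of $\bar I$ have $0<x<4$.

\medskip\noindent\textbf{Step 4}: The supremum $D$ is attained.

Let $D'<D$. Among the stable sheaves with $0<x<4$ and $\theta>0$, choose one of minimal rank, and with $\theta$ maximal for that rank. Its double dual $P$ is extremal. Apply Step 3 to a nonzero map $P\to F$.

Suppose $V_+\neq0$. Then $r(\bar I)<r(P)$, so $\theta(I)\leq0$ and $\theta(V_+)\geq\theta(P)>0$. By extremality, $V_+$ is stable of rank $r(P)$. But then $I$ is a nonzero subsheaf of $F$, so $\theta(V_+)>\theta(P)$. This contradicts extremality.

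Thus $V_+=0$. It follows that $d(V)<0$, and so $\varepsilon\,r(P)<d(P)<4\rho$. Now keep $F$ fixed and let $D'\to D$. The sheaves $P$ have bounded rank, slope and discriminant, so they give finitely many points. One of them must satisfy $e(P)=D\,d(P)$.

\medskip\noindent\textbf{Step 5}: A second point on the line.

Take $D'=D$ and the sheaf $P$ just found. Every stable sheaf with $0<x<4$ has $\theta\leq0$, so $P$ is extremal. Writing $x=x(P)$, we have $\frac12-2\Delta(P)=x(D-x)$. Hence $\chi(P,P)=2r^2x(D-x)$. This is a positive integer, so $2r^2x\geq1/(D-x)$.

Apply Step 3 to the evaluation map $\Hom(P,F)\otimes P\to F$. By (\ref{manymaps}),
$$\frac{d(V)}{\rho}\geq2r^2x\left((s-x)^2+x(D-x)\right)-4\geq\frac{(s-x)^2+x(D-x)}{D-x}-4 .$$
At $s=t$ the right side equals $(D/2-2)^2/(D-x)$, which is positive. So we may choose $s$ close enough to $t$ that $d(V)>0$. Then $V_+\neq0$ and $\theta(V_+)=-\theta(I)\geq0$. Hence some factor $P'$ of $V_+$ has $\theta(P')=0$.

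The sheaf $V$ is reflexive, since $F$ is pure of dimension $2$, and $\Hom(P,V)=0$. So $V$ has no subsheaf of slope $\mu(P)$, and $\mu(P')<\mu(P)$. The line $\theta=0$ thus contains two distinct rational points. It also contains $(\beta,\frac{\beta^2}2-\frac14)$. Therefore $\beta$ is algebraic, a contradiction.
\end{proof}

\section{Main results}\label{results}

We now combine Sections \ref{polygons} and \ref{modifications} to prove the following theorem.

\begin{theorem}\label{main}
Let $\mu,\Delta\in\mathbb Q$.
\begin{enumerate}
\item We have $\delta(\mu)\leq\Dm(\mu)\leq\max\{\delta(\mu),1/4\}$.
\item We have $\delta(\mu)>1/4$ if and only if $\mu$ lies in the gap of a helix. In that case $\delta(\mu)=\min\{q_0(\mu),q_2(\mu)\}$ for this helix, and there is a stable sheaf of slope $\mu$ and discriminant $\delta(\mu)$.
\item If $\Delta>1/4$, a semistable sheaf of slope $\mu$ and discriminant $\Delta$ exists if and only if $\Delta\geq\delta(\mu)$. If moreover $\Delta>\delta(\mu)$, then $\ch_3/r$ can be any rational number.
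\end{enumerate}
\end{theorem}

The remaining ingredient is the following descent.

\begin{lemma}\label{descent}
If $\Dm(\mu)>1/4$, then $\mu$ lies in the gap of a helix.
\end{lemma}

\begin{proof}
By continuity, some open interval around $\mu$, of length $\eta>0$, contains no constructive slope. Suppose that $\mu$ lies in no gap. Start with the helix of line bundles, indexed so that $\mu_1<\mu<\mu_2$.

Given any helix with $\mu_1<\mu<\mu_2$, we have $\mu<\xi^+$ or $\mu>\xi^-$. In the first case, let $(A_k)$ be the series with $(A_0,A_1)=(E_0,E_1)$. There is $k\geq1$ with $\mu(A_k)<\mu<\mu(A_{k+1})$, and we make the \emph{left move}
$$(E_0,E_1,E_2,E_3)\longmapsto(E_3(-4),A_k,A_{k+1},E_2).$$
In the second case we make the symmetric \emph{right move}, using the series of $(E_2,E_3)$. This gives an infinite sequence of helices with nested intervals $(\mu_1,\mu_2)$ of length at least $\eta$. A left move strictly decreases $\mu_2$, and a right move strictly increases $\mu_1$.

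Suppose first that $\mu_1$ is eventually constant. From then on all moves are left moves with $k=1$, and $E_1$ does not change. Let $w_n$ be the value of $\mu_2-\mu_1$ after $n$ moves. For large $n$, the value of $\mu_1-\mu_0$ after $n$ moves is $4-w_{n-2}$. Lemma \ref{series}(1) gives
$$w_{n+1}(4-w_{n-2})<\frac1{2r(E_1)^2}=\frac12-2\Delta(E_1).$$
Since $0<\mu-\mu_1\leq\lim w_n\leq1$, Proposition \ref{interval} gives $\Dm(\mu)\leq1/4$, a contradiction. By symmetry, $\mu_2$ is not eventually constant either.

So both endpoints change infinitely often, and $r(E_1)$ and $r(E_2)$ tend to infinity. Consider a late left move, with the notation of Lemma \ref{series}. We have $u_k\geq\eta$ and $u_{k-1}u_k<1/(2r_k^2)<\eta^2$. Hence $u_{k-1}<u_k$, and so $r_{k-1}>r_{k+1}$. The sequence $\sigma_j=r_j+r_{j+1}$ is convex, because $\sigma_{j-1}+\sigma_{j+1}=h\sigma_j$. From $\sigma_{k-1}>\sigma_k$ we therefore get $\sigma_0>\sigma_k$. Thus every late left move strictly decreases $r(E_0)+\dots+r(E_3)$. The same holds for right moves, and this is impossible.
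\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{allgood} gives $\delta\leq\Dm$. If $\mu$ lies in the gap of a helix, the same proposition gives a stable sheaf with discriminant $\mu^2/2-\Pi(\mu)\leq\delta(\mu)$. Hence
$$\Dm(\mu)=\delta(\mu)=\min\{q_0(\mu),q_2(\mu)\},$$
and this number exceeds $1/4$ by Lemma \ref{series}(2). If $\mu$ lies in no gap, then $\delta(\mu)\leq\Dm(\mu)\leq1/4$ by Lemma \ref{descent}. This proves (1) and (2).

In (3), necessity follows from (1). Existence follows from (2) when $\Delta=\delta(\mu)$, and from (1) and Lemma \ref{fill} when $\Delta>\delta(\mu)$.
\end{proof}

\begin{example}\label{table}
For $d\geq 1$, let $M_d$ be the kernel of $\mathrm H^0(\OO(d))\otimes\OO\to\OO(d)$. Here are three gaps. In each of them $\delta=q_0$ to the left of $v$ and $\delta=q_2$ to the right.
$$\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c|c}
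(E_0,E_1,E_2,E_3)&\text{gap}&q_0&q_2&v&\delta(v)\\ \hline
(\OO(-1),\OO,\OO(1),\OO(2))&\left(\frac{\sqrt3-1}2,\frac{3-\sqrt3}2\right)&\frac{\mu(\mu+1)}2&\frac{(1-\mu)(2-\mu)}2&\frac12&\frac38\\
(\OO(-2),\OO,M_1^\vee,\OO(1))&\left(\frac{\sqrt6-2}2,\frac{2-\sqrt2}2\right)&\frac{\mu(\mu+2)}2&\frac{(1-\mu)^2}2&\frac14&\frac9{32}\\
(\OO(-3),\OO,M_2^\vee,M_1^\vee)&\left(\frac{\sqrt{11}-3}2,\frac{3-\sqrt3}6\right)&\frac{\mu(\mu+3)}2&\frac{\mu(\mu-1)}2+\frac13&\frac16&\frac{19}{72}
\end{array}$$
There is a gap between the slopes of any pair, so $[0,1]$ contains infinitely many gaps.
\end{example}

\section{A further obstruction}\label{further}

In this section we show that near an integer slope the sharp bound is much larger than $\delta$. The extremal sheaves are the syzygy bundles $M_d$ of Example \ref{table}, which are semistable by \cite{Fle84}.

\begin{theorem}\label{conic}
Let $E$ be a semistable sheaf of slope $\mu\in[-1,1]$, and let $u=|\mu|(3-|\mu|)/2$. Then $\Delta(E)\geq\sqrt u-u$. Equality holds for $M_d$, for every $d\geq1$.
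\end{theorem}

The proof uses tilt stability \cite{BMT14} and Li's induction on the discriminant \cite[Proposition 3.2]{Li19a}. For $\sigma=(b,w)$ with $w>b^2/2$, we consider semistability in the tilted heart $\mathrm{Coh}^b(\PP^3)$ with respect to $(\ch_2-wr)/(\ch_1-br)$. We need the following facts. For (1)--(3) see \cite[Sections 2, 3 and Appendix B]{BMS16}, and for (4) see \cite{Mac14} and \cite[Theorem 4.2]{BMS16}.
\begin{enumerate}
\item A $\sigma$-semistable object has $\overline\Delta:=\ch_1^2-2r\,\ch_2\geq0$. If it is destabilized along a wall through $\sigma$, and $b\neq\mu$, then it is an extension of $\sigma$-semistable objects of the same tilt slope and smaller $\overline\Delta$.
\item Let $E$ be a stable reflexive sheaf. Then $E$ (for $b<\mu(E)$) or $E[1]$ (for $b>\mu(E)$) is $\sigma$-semistable for $w\gg0$. For line bundles this holds for all $w$.
\item An object of nonzero rank that is $\sigma$-semistable for all $w\gg0$ is either a semistable sheaf, or has $\mathcal H^{-1}$ semistable and $\dim\mathcal H^0\leq1$.
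\item A $(0,w)$-semistable object satisfies $2w\overline\Delta+4\ch_2^2-6\,\ch_1\ch_3\geq0$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{conic}]
By duality and Bogomolov's inequality, we may assume $-1<\mu<0$. We must show that no semistable sheaf lies in the convex set
$$\Omega=\left\{(\mu,\nu)\ :\ -1<\mu<0,\ \ 2\nu>-3\mu-\sqrt{-6\mu-2\mu^2}\right\}.$$
The closure of $\Omega$ contains every $\sigma=(b,w)$ with $-1\leq b\leq0$, and we use only such $\sigma$.

Suppose the claim fails. Consider the objects of nonzero rank that lie in $\Omega$ and are $\sigma$-semistable for some $\sigma$ with $b\neq\mu$. Choose one with $\overline\Delta$ minimal. It remains semistable for all $\sigma$ on the same side of $b=\mu$. Indeed, at a wall, one of the objects in (1) would lie on the half-open segment from it towards $\sigma$, hence in $\Omega$.

By (3), after passing to a factor and its double dual, the minimum is attained by a stable reflexive sheaf $E$. By (2) and the previous paragraph, $E$ is $\sigma$-semistable for $-1\leq b<\mu$, and $E[1]$ is $\sigma$-semistable for $\mu<b\leq0$.

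We have $\Delta(E)<\sqrt u-u\leq1-u<(1+\mu)(4+\mu)/2$. This says that the segment from $\OO(-4)$ to $E$ passes strictly above $(-1,\frac12)$. At a point $\sigma=(-1,w)$ below this segment, $E$ has larger tilt slope than $\OO(-4)[1]$. Hence $\mathrm H^2(E)=\Hom(E,\OO(-4)[1])^*=0$. Also $\mathrm H^0(E)=0$, so
$$\chi(E)=\ch_3+2\ch_2+\tfrac{11}6\ch_1+r\leq0 .$$
Apply (4) to $E[1]$ and let $w\to0$. Since $\ch_1<0$, we can eliminate $\ch_3$ to get
\begin{equation}\label{ellipse}
4\ch_2^2+12\,\ch_1\ch_2+11\,\ch_1^2+6r\,\ch_1\geq0 .
\end{equation}
With $\nu=\ch_2/r$, this reads $(2\nu+3\mu)^2\geq-6\mu-2\mu^2$. Bogomolov's inequality gives $2\nu+3\mu<0$. So $E$ is not in $\Omega$, a contradiction.

Finally, $M_d$ has $(r,\ch_1,\ch_2)=\left(\frac16(d^3+6d^2+11d),-d,-\frac{d^2}2\right)$, which gives equality in (\ref{ellipse}).
\end{proof}

\begin{corollary}\label{cusp}
As $\mu\to0$ we have $\Dm(\mu)\sim\sqrt{3|\mu|/2}$, whereas $\delta(\mu)\leq2|\mu|$.
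\end{corollary}

\begin{proof}
Theorem \ref{conic} gives the lower bound for $\Dm$, with equality at the slopes $\mu(M_d)=-6/(d^2+6d+11)$. There $\Dm\sim3/d$. Consecutive slopes differ by $O(d^{-3})$, so by Proposition \ref{holder} the function $\Dm$ varies by $O(d^{-3/2})$ between them. This proves the first claim.

Every polygon is convex and satisfies $\Pi(x+4)=\Pi(x)+4x+8$. So its one-sided derivatives at $x$ lie in $[x-2,x+2]$. Hence $\delta$ is $2$-Lipschitz, and $\delta(0)\leq\Dm(0)=0$.
\end{proof}

\end{document}
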